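\documentclass[12pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}^d}
\newcommand{\Zt}{\widetilde{\mathbb{Z}}^d}
\newcommand{\R}{\mathbb{R}^d}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\one}{\mathbf{1}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\av}[1]{\langle #1\rangle_\psi}

\begin{document}

\title[Distance between macroscopic clusters]{The limiting law of the distance between macroscopic clusters for metric graph Gaussian free fields}
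\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a limit law for the smallest graph distance between two sign clusters of diameter at least $\delta N$ in a box of size $N$, for the Gaussian free field on the metric graph of $\mathbb{Z}^d$ with $d\ge 6$. Uniformly in $\chi>0$, this distance is at most $\chi$ with probability $(1+o(1))(1-\exp\{-\gamma\chi^{1/2}N^{d-2}\theta_d(N)\})$. Here $\theta_d$ is the one-arm probability, and $\gamma$ is an explicit functional of super-Brownian motion. Cai and Ding had determined this probability up to constants, for $d\neq 6$ and a small value of $\delta$. At the critical dimension $d=6$, the distance turns out to be of order $N^{-4}/\log N$.

The proof also shows that the hitting probabilities of a cluster converge to those of super-Brownian motion for all $d\ge6$, and that $N^2\theta_d(N)$ converges for $d\ge 7$.
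\end{abstract}

\maketitle

\section{Introduction}

This paper is about how closely two large sign clusters of the Gaussian free field (GFF) approach each other. We begin with the model. For $d\ge3$, the metric graph $\Zt$ is obtained from $\Z$ by turning each edge $e$ into an interval $I_e$ of length $d$. Let $G$ be the Green's function of simple random walk on $\Z$. The GFF $\phi$ on $\Zt$ is built in two steps.
\begin{enumerate}
\item[(i)] On the vertices, $\phi$ is the centered Gaussian field with covariance $G$.
\item[(ii)] The vertex values are joined along the edges by independent Brownian bridges, of variance $2$ per unit length.
\end{enumerate}
A \emph{sign cluster} is a connected component of $\{\phi\ne0\}$. Lupu \cite{Lupu} showed that the sign clusters are bounded, computed their two-point function, and identified them with the clusters of the loop soup of intensity $\frac12$.

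Let $B(N)=[-N,N]^d\cap\Z$, let $\partial B(N)$ be its inner boundary, and let $\theta_d(N)$ be the probability that $\{\phi\ge0\}$ connects the origin to $\partial B(N)$. The order of this one-arm probability is now known in every dimension:
\begin{equation}\label{onearm}
\theta_d(N)\asymp
\begin{cases}
N^{1-d/2},& 3\le d\le5,\\
N^{-2}(\log N)^{1/2},& d=6,\\
N^{-2},& d\ge7.
\end{cases}
\end{equation}
For $d\neq 6$ this is due to Cai and Ding \cite{CDhigh,CDone}, and for $d=3$ independently to Drewitz, Pr\'evost and Rodriguez \cite{DPRone}; see \cite{DW} for earlier bounds. The case $d=6$ is Theorem 1.1 of Gao's recent preprint \cite{Gao}, and has also been announced by Rodriguez, Shi and Zhang \cite{RSZ}. Apart from Lupu's results, \eqref{onearm} is the only percolation estimate used in the proofs of our theorems.

\subsection{Graph distance between macroscopic clusters}

Let $\widetilde B(N)$ be the union of the edges that meet $(-N,N)^d$. Let $\mathfrak C_{N,\delta}$ be the family of sign clusters that lie in $\widetilde B(N)$ and have diameter at least $\delta N$ in the metric of $\Zt$. We study
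\[
\mathcal D_{N,\delta}:=\min\{\operatorname{dist}(\cC,\cC'):\cC\ne\cC'\in\mathfrak C_{N,\delta}\},\qquad \min\emptyset:=\infty .
\]
Building on their two-arm estimates \cite{CDtwo}, Cai and Ding \cite[Theorem 1.1]{CDsep} proved that for $d\ne6$ there is a small $c_1>0$ with
\begin{equation}\label{old}
\PP(\mathcal D_{N,c_1}\le\chi)\asymp\big(\chi^{1/2}N^{(\frac d2-1)\vee(d-4)}\big)\wedge1 .
\end{equation}
This leaves out the critical dimension. It also gives only a positive probability, however large $\chi$ is, that two macroscopic clusters come within distance $\chi$.

We find the exact asymptotics for all $d\ge6$. Let $\NN_x$ be the canonical measure of super-Brownian motion started at $x$, with spatial generator $\frac1{2d}\nabla^2$ and branching mechanism $u\mapsto u^2$. Let $\cR$ be its range. Write $\cM_\delta$ for the family of subsets of $(-1,1)^d$ whose $\ell^1$-diameter is at least $\delta/d$, and set
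\begin{gather*}
U_*:=\NN_0\big(\cR\not\subset(-1,1)^d\big),\qquad J(\delta):=\int_{\R}\NN_x(\cR\in\cM_\delta)^2\,dx,\\
\gamma(d,\delta):=2\sqrt{2G(0,0)}\;J(\delta)/U_* .
\end{gather*}

\begin{theorem}\label{main}
Let $d\ge6$ and $0<\delta<2d^2$. Then $\gamma=\gamma(d,\delta)\in(0,\infty)$, and as the integer $N$ tends to infinity, uniformly in $\chi>0$,
\begin{equation}\label{maineq}
\PP(\mathcal D_{N,\delta}\le\chi)=(1+o(1))\Big(1-\exp\big\{-\gamma\,\chi^{1/2}N^{d-2}\theta_d(N)\big\}\Big).
\end{equation}
In particular, $\gamma N^{d-2}\theta_d(N)\,\mathcal D_{N,\delta}^{1/2}$ converges in law to a standard exponential variable.
\end{theorem}

The range of $\delta$ cannot be enlarged, since $\widetilde B(N)$ has diameter $2d^2N+O(1)$ and $J(2d^2)=0$. For $d=6$, the theorem and \eqref{onearm} give
\[
\PP(\mathcal D_{N,\delta}\le\chi)\asymp\big(\chi^{1/2}N^2(\log N)^{1/2}\big)\wedge1 .
\]
Together with \eqref{old}, this shows that the order is $(\chi^{1/2}N^{d-2}\theta_d(N))\wedge 1$ for every $d\ge3$, when $\delta$ is a suitable small constant.

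As in \cite{CDsep}, we first count the edges that separate two macroscopic clusters, and then ask whether the gap on one of them is tiny. The new step is a law of large numbers for a weighted count of these \emph{contacts}. It rests on three observations.
\begin{enumerate}
\item[(a)] The density of contacts appears as the Laplacian of a weighted one-arm function, by an exact identity (Lemma \ref{ibp}).
\item[(b)] For $d\ge6$, a typical macroscopic cluster has capacity $o(N^{d-2})$. Its number of contacts is then, on average, its capacity times a one-arm function. Either of the two clusters can play this role, and the symmetry forces the contact density to factorize (Proposition \ref{fact}).
\item[(c)] Combining (a) and (b) gives the equation $\frac1{2d}\nabla^2U=U^2$ of super-Brownian motion. The computation is insensitive to the removal of two clusters, which gives concentration.
\end{enumerate}
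Weighted one-arm functions were used in \cite{CDone}, and the link between contacts and capacity appears as a heuristic in \cite[Section 2]{CDtwo}. We also use ghost fields, a classical device in percolation \cite{AB}.

\begin{remark}[low dimensions]
The restriction $d\ge6$ is necessary. For $3\le d\le5$, a box of radius $n$ is connected to distance $N$ with probability $O((n/N)^{d/2-1})$ \cite{CDone}. Cover $B(N)$ by boxes of radius $\epsilon N$, with $\epsilon=\epsilon(\delta)$ small, and apply the FKG inequality for the loop soup. This gives $\liminf_N\PP(\mathcal D_{N,\delta}=\infty)>0$, so \eqref{maineq} fails. We do not prove a limit law in these dimensions. The scaling limit of \cite{CDscale} would be the natural starting point.
\end{remark}

\subsection{Hitting probabilities}

For $A\subset\R$ put $U_A(x):=\NN_x(\cR\cap A\ne\emptyset)$ and $A_N:=NA\cap\Z$.

\begin{theorem}\label{hit}
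Let $d\ge6$, let $K\subset\R$ be compact with interior $K^\circ$, and let $x\notin K$. Let $\pi_N$ be the probability that $\{\phi\ge0\}$ connects $\lfloor Nx\rfloor$ to $K_N$. Then
\[
\frac{U_{K^\circ}(x)}{U_*}\le\liminf_{N\to\infty}\frac{\pi_N}{\theta_d(N)}\le\limsup_{N\to\infty}\frac{\pi_N}{\theta_d(N)}\le\frac{U_K(x)}{U_*}.
\]
Moreover, if $d\ge7$, then $N^2\theta_d(N)$ converges to a limit in $(0,\infty)$.
\end{theorem}

Thus for $d\ge7$, the variable $N^{2d-8}\mathcal D_{N,\delta}$ converges to a Weibull law of shape $\frac12$. For $d=6$ we do not prove that $N^2(\log N)^{-1/2}\theta_6(N)$ converges, so there \eqref{maineq} has to be normalized by $\theta_6(N)$ itself.

A super-Brownian limit for $d>6$ was conjectured by Werner \cite{Werner}. Gao \cite{Gao} predicts it for $d=6$, and announces work on this question and on the two-arm probability. For high-dimensional Bernoulli percolation, such limits and sharp one-arm asymptotics were obtained in \cite{BH,CCFK}. For long-range percolation at its critical dimension, see \cite{Hut}.

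\textbf{Statements about constants.} We write $f\lesssim g$ if $f\le Cg$, and $f\asymp g$ if also $g\lesssim f$. Constants may depend on $d$, on $\delta$, on a fixed test function, and on the constants implicit in the hypotheses. They never depend on $N$ or $\chi$.

\textbf{Organization of this paper.} Section \ref{s2} collects the tools. Section \ref{s3} reduces Theorem \ref{main} to a law of large numbers, Proposition \ref{lln}. Sections \ref{s4} and \ref{s5} establish the identity and the factorization described above. Theorem \ref{hit} is proved in Section \ref{s6}, and Proposition \ref{lln} in Section \ref{s7}.

\section{Preliminaries}\label{s2}

\subsection{Basic notation}
From now on $d\ge6$ and $\theta:=\theta_d(N)$. We write $|\cdot|$ for the sup norm, $\|\cdot\|$ for the Euclidean norm, and $B_x(r):=x+B(r)$. The discrete Laplacian is $\Delta q(x):=\frac1{2d}\sum_{y\sim x}(q(y)-q(x))$. By \eqref{onearm}, we have $\theta_d(\epsilon N)\lesssim\epsilon^{-2}\theta$ for $N^{-1}\le\epsilon\le1$, and
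\begin{equation}\label{many}
N^{d-4}\theta\to\infty .
\end{equation}

\subsection{Killed random walk}
A \emph{zero set} is a compact set $D\subset\Zt$ with finitely many components, each containing a vertex. For neighbors $x\notin D$ and $y\in D$, let $s_D(x,y)\in(0,2d]$ be twice the length of the component of $I_{\{x,y\}}\setminus D$ containing $x$. For $x\in\Z\setminus D$ define
\[
k_D(x):=\sum_{y\sim x,\,y\in D}\frac1{s_D(x,y)},\qquad
L_Dq(x):=k_D(x)q(x)+\frac1{2d}\sum_{y\sim x,\,y\notin D}(q(x)-q(y)).
\]
Functions on $\Z\setminus D$ are extended by zero. Since $s_D\le2d$, any $q\ge0$ that vanishes on $D$ satisfies
\begin{equation}\label{LD}
-L_Dq\le\Delta q,\qquad \sum_x|\Delta q+L_Dq|(x)\le2\sum_xk_D(x)q(x).
\end{equation}

Watch Brownian motion on $\Zt$ at the vertices, using its total local time there as the clock. This gives a rate-one simple random walk $S$, with law $P_x$. Let $\tau_D$ be the time at which the Brownian motion hits $D$, and $X_D$ the hitting point. The walk killed at $\tau_D$ has generator $-L_D$ and Green's function $G_D$. Let $\sigma$ be an independent exponential time of mean $t\ge1$, and put
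\[
H_D(x):=P_x(\tau_D<\infty),\quad p_D^t(x):=P_x(\sigma<\tau_D),\quad p^\infty_D:=1-H_D,\quad e_D:=k_Dp_D^\infty .
\]
Then $E_x[\sigma\wedge\tau_D]=tp_D^t(x)$, and
\begin{equation}\label{pdiff}
p_D^t(x)-p_D^\infty(x)=E_x[H_D(S_\sigma);\sigma<\tau_D].
\end{equation}
The function $e_D$ is the equilibrium measure of $D$, moved to the adjacent outside vertices. Hence $\capa(D)=\sum_xe_D(x)$ and
\begin{equation}\label{eqm}
H_D(z)\asymp\sum_xG(z,x)e_D(x).
\end{equation}

\begin{lemma}\label{walk}
Let $D$ be a zero set and $x\in\Z\setminus D$.
\begin{enumerate}
\item[(a)] Let $A,b\ge0$ and $r\ge1$. If $0\le q\le A$ on $B_x(r+1)$ and $L_Dq\le b$ on $B_x(r)$, then
\[
q(x)\le p_D^t(x)\big[A(1+t/r^2)+bt\big],\qquad q(x)\le(A/r^2+b)\sum_{z\in B_x(r)}G_D(x,z).
\]
\item[(b)] $k_D(x)P_x(S_\sigma=z,\sigma<\tau_D)\le2P_x(S_\sigma=z)$. In particular, $e_D\le k_Dp_D^t\le2$.
\item[(c)] For $\eta\in(0,1)$, $\#\{H_D>\eta\}\lesssim(\capa(D)/\eta)^{d/(d-2)}$. Moreover,
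\[
\sum_xk_D(x)p_D^t(x)\lesssim\capa(D)+t^{-1}\capa(D)^{d/(d-2)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\rho$ be the exit time of $B_x(r)$ and $\zeta:=\rho\wedge\sigma\wedge\tau_D$. Optional stopping gives $q(x)\le AP_x(\rho\wedge\sigma<\tau_D)+bE_x\zeta$. Since $\|S_s-x\|^2-s$ is a martingale, $P_x(\rho<\sigma\wedge\tau_D)\le r^{-2}E_x\zeta$. Now use $E_x\zeta\le tp^t_D(x)$. Omitting $\sigma$ gives the second bound.

(b) Let $G_D^t:=(L_D+1/t)^{-1}$ and $G^t:=G^t_\emptyset$. Then $P_x(S_\sigma=z,\sigma<\tau_D)=G_D^t(x,z)/t$. By symmetry and the Markov property, $G_D^t(x,z)\le G^t_D(x,x)G^t(x,z)/G^t(x,x)$. Finally, $k_D(x)G_D^t(x,x)\le1$ and $G^t(x,x)\ge\frac12$.

(c) Let $Q:=\{H_D>\eta\}$. Summing \eqref{eqm} over $Q$ gives $\eta\,\#Q\lesssim\capa(D)(\#Q)^{2/d}$. Next take $\eta=\frac12$. By \eqref{pdiff},
\[
\tfrac12p_D^t(x)\le p_D^\infty(x)+t^{-1}\sum_{z\in Q}G_D(x,z).
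\]
Multiply by $k_D(x)$, sum over $x$, and use $\sum_xG_D(z,x)k_D(x)\le1$.
\end{proof}

\subsection{Sign clusters}
Let $\PP^D$ be the law of the GFF with zero boundary condition on $D$. We omit $D$ when it is empty. Let $\cC_x$ be the closure of the sign cluster of $x$, with $\cC_x=\emptyset$ for $x\in D$. We write $x\lr A$ if $\cC_x$ meets $A$. The following facts are standard consequences of the strong Markov property and the isomorphism theorem \cite{Lupu}.
\begin{enumerate}
\item[(P1)] Under $\PP^D$, given the union $Z$ of the clusters of finitely many points and the field on $Z$, the field off $Z$ has law $\PP^{D\cup Z}$.
\item[(P2)] Given $|\phi|$, the signs of the clusters are independent and uniform. If $\varrho$ is the correlation of $\phi_x$ and $\phi_y$ under $\PP^D$, then $\PP^D(x\lr y)=\frac2\pi\arcsin\varrho$, and
\[
\EE^D[|\phi_x|;x\lr y]=\varrho\sqrt{2G_D(x,x)/\pi},\qquad \EE^D[|\phi_x\phi_y|;x\lr y]=G_D(x,y).
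\]
\item[(P3)] The law of $|\phi|$ under $\PP^D$ is stochastically decreasing in $D$. Increasing functions of $|\phi|$ are positively correlated.
\end{enumerate}

\begin{lemma}\label{weight}
For finite $A\subset\Z\setminus\{x\}$, let $u_A(x):=\EE[|\phi_x|;x\lr A]$. Then $u_A(x)\le\sqrt{\pi G(0,0)/2}\;\PP(x\lr A)$. The ratio of the two sides tends to $1$ as the distance from $x$ to $A$ tends to infinity, uniformly in $A\neq\emptyset$.
\end{lemma}

\begin{proof}
Write $A=\{z_1,\dots,z_n\}$ and $Z_i:=\bigcup_{j<i}\cC_{z_j}$. Let $\varrho_i$ be the correlation of $\phi_x$ and $\phi_{z_i}$ under $\PP^{Z_i}$, taken to be $0$ if either point lies in $Z_i$. By (P1) and (P2),
\[
\PP(x\lr A)=\frac2\pi\sum_i\EE\arcsin\varrho_i,\qquad u_A(x)=\sqrt{\frac2\pi}\sum_i\EE\Big[\varrho_i\sqrt{G_{Z_i}(x,x)}\Big].
\]
The inequality follows. Next, $\varrho_i^2=P_x(\tau_{z_i}<\tau_{Z_i})P_{z_i}(\tau_x<\tau_{Z_i})$ is uniformly small when $A$ is far from $x$. It is also decreasing in $Z_i$, so by (P3) the two factors in the last expectation are positively correlated. Finally,
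\[
G(0,0)-\EE G_{Z_i}(x,x)\le\EE[\phi_x^2;x\lr A]\to0. \qedhere
\]
\end{proof}

\textbf{Contacts.} For $x\sim y$ define
\[
w_{xy}:=\frac{|\phi_x|+|\phi_y|}{2d}\,\one_{x\nlr y}.
\]
When $x\nlr y$, the \emph{gap} $g_{xy}$ is the distance between the two extreme zeros of $\phi$ on $I_{\{x,y\}}$. Let $\cV$ be the $\sigma$-field generated by $(|\phi_x|)_{x\in\Z}$ and the set of edges on which $\phi$ has a zero. The vertex sets of the clusters are $\cV$-measurable.

\begin{lemma}\label{edge}
Under $\PP^D$ and given $\cV$, the restrictions of $|\phi|$ to the edges $\{x,y\}$ with $x,y\notin D$ and $x\nlr y$ are independent. For such an edge, $0<\chi<d$, and a standard Gaussian $\mathcal N$,
\begin{gather}
\PP^D(g_{xy}\le\chi\mid\cV)=P\Big(|\mathcal N|\le w_{xy}\sqrt{2\chi/(1-\chi/d)}\Big),\label{gap}\\
\EE^D\big[|\phi_x|/s_{\cC_y}(x,y)\mid\cV\big]=w_{xy}.\label{swap}
\end{gather}
\end{lemma}

\begin{proof}
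Put $\alpha=|\phi_x|$ and $\beta=|\phi_y|$. By the reflection principle, $|\phi|$ on these edges is given by the moduli of independent standard Brownian bridges of duration $2d$, from $\alpha$ to $-\beta$. Let $\mathfrak p_s(\alpha):=(2\pi s)^{-1/2}e^{-\alpha^2/2s}$ and $\mathfrak f_s(\alpha):=\frac\alpha s\mathfrak p_s(\alpha)$. Recall that the convolution in $s$ of $\mathfrak f_s(\alpha)$ and $\mathfrak f_s(\beta)$ is $\mathfrak f_s(\alpha+\beta)$. Decomposing at the first and last zeros, we see that $s_{\cC_y}(x,y)$ and $2g_{xy}$ have respective densities
\[
\frac{\mathfrak p_s(\alpha)\,\mathfrak f_{2d-s}(\beta)}{\mathfrak p_{2d}(\alpha+\beta)},\qquad \frac{\mathfrak p_s(0)\,\mathfrak f_{2d-s}(\alpha+\beta)}{\mathfrak p_{2d}(\alpha+\beta)} .
\]
Integrating $\alpha/s$ against the first gives \eqref{swap}. The substitution $z=(\alpha+\beta)\sqrt{s/(2d(2d-s))}$ in the second gives \eqref{gap}.
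\end{proof}

A \emph{cluster functional} is a nonnegative function $F(\cC)$ of the vertex set of $\cC$ and the values of $|\phi|$ on it, with $F(\emptyset)=0$. The \emph{contact density} of two such functionals is
\[
\omega^D_{F,F'}(x):=\sum_{y\sim x}\EE^D\big[w_{xy}F(\cC_x)F'(\cC_y)\big].
\]
By \eqref{swap} and (P1),
\begin{equation}\label{flux}
\omega^D_{F,F'}(x)=\EE^D\sum_{\cC}F'(\cC)\,k_\cC(x)\,\EE^{D\cup\cC}\big[|\phi_x|F(\cC_x)\big],
\end{equation}
where $\cC$ runs over the clusters that contain a vertex. The same identity holds for each edge $\{x,y\}$ separately.

\subsection{Super-Brownian motion}\label{sbm}
We use the following classical facts \cite{Iscoe,LeGall}. Under $\NN_x$, the range $\cR$ is compact and connected, contains $x$, and is the support of the total occupation measure $\mathcal O$. The family $(\NN_x)$ is translation invariant, and under $\NN_0$ the law of $\lambda\cR$ is $\lambda^2$ times that of $\cR$.

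For continuous, compactly supported $\varphi\ge0$, the function $U_\varphi(x):=\NN_x[1-e^{-\mathcal O(\varphi)}]$ is continuous, vanishes at infinity, and solves
\begin{equation}\label{pde}
\tfrac1{2d}\nabla^2U=U^2-\varphi
\end{equation}
in the sense of distributions. It is the only nonnegative function with these properties, since the difference of two such solutions is subharmonic where it is positive. For closed $K$, the function $U_K$ is smooth off $K$ and solves $\frac1{2d}\nabla^2U=U^2$ there. If $K$ is a ball, $U_K$ blows up at $\partial K$.

We record two consequences. For $\epsilon\in\mathbb R$, let $\cM_\delta^\epsilon$ consist of the subsets of $(-1-\epsilon,1+\epsilon)^d$ with $\ell^1$-diameter at least $\delta/d-\epsilon$. Let $O:=(-1,1)^d$ and $x\in O$. By scaling, the diameter of $\cR$ and $\inf\{\lambda:\cR-x\subset\lambda(O-x)\}$ have atomless laws under $\NN_x$. Also $\NN_x(\cR\in\cM_\delta)\le C\delta^{-2}$. Hence $J$ is finite and continuous, and
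\begin{equation}\label{cont}
\int\NN_x(\cR\in\cM_\delta^\epsilon)^2\,dx\to J(\delta)\qquad(\epsilon\to0).
\end{equation}
Next, if $K\subset O$ is a closed ball, then $\NN_x(\cR\subset O,\,\cR\cap K\ne\emptyset)=U_{O^c\cup K}(x)-U_{O^c}(x)$. This is positive on $O\setminus K$ by the strong maximum principle. Placing $x$ and $K$ near opposite corners shows that $J(\delta)>0$ for $\delta<2d^2$.

\section{Proof of Theorem \ref{main}}\label{s3}

Let $\fM=\fM_{N,\delta}$ be the family of clusters $\cC$ with $(\cC\cap\Z)/N\in\cM_\delta$. The total weight of the contacts between them is
\[
W:=\frac12\sum_x\sum_{y\sim x}w_{xy}\one\{\cC_x,\cC_y\in\fM\}.
\]

\begin{proposition}\label{lln}
For $0<\delta<2d^2$, we have $W/(N^{d-2}\theta)\to\frac{\sqrt\pi}2\gamma(d,\delta)$ in $L^1$.
\end{proposition}

We now deduce Theorem \ref{main}. For $\delta'<\delta$ and large $N$, we have $\fM_{N,\delta}\subset\mathfrak C_{N,\delta}\subset\fM_{N,\delta'}$, identifying clusters with their closures. Since $\gamma$ is continuous in $\delta$, it suffices to prove \eqref{maineq} for the minimal distance $\mathcal D'$ between clusters of $\fM$.

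Put $\xi:=\gamma\chi^{1/2}N^{d-2}\theta$. By monotonicity in $\chi$, it is enough to show that for each fixed $M$,
\begin{equation}\label{goal}
\PP(\mathcal D'\le\chi)=1-e^{-\xi}+o(\xi)\quad\text{uniformly for }\xi\le M .
\end{equation}
In this range $\chi\le C(M)N^{-4}$.

Let $\mathsf G$ be the event that some edge joining two distinct clusters of $\fM$ has gap at most $\chi$. Then $\mathsf G\subset\{\mathcal D'\le\chi\}$. If $\mathcal D'\le\chi$ and $\mathsf G$ fails, a shortest path between two such clusters passes through a vertex $z$ that belongs to neither. So $z$ has neighbors $y,y'$ in distinct clusters of $\fM$, with $z\nlr y$, $z\nlr y'$ and $g_{zy},g_{zy'}\le\chi$. By (P1) and (P3), two given vertices lie in distinct clusters of $\fM$ with probability $O(\theta^2)$. Lemma \ref{edge} and the Gaussian tail of $\phi$ therefore give
\[
\PP(\mathcal D'\le\chi,\mathsf G^c)\lesssim\chi N^d\theta^2(\log N)^2=o(\xi).
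\]

Let $Y:=\frac2{\sqrt\pi}\chi^{1/2}W$. By Proposition \ref{lln}, $\EE|Y-\xi|=o(\xi)$. By Lemma \ref{edge}, we always have $\PP(\mathsf G\mid\cV)\lesssim Y$. On the event $\mathsf A:=\{\max_{x\in B(N)}|\phi_x|\le\log N\}$, all the numbers $w_{xy}\chi^{1/2}$ are uniformly small, and the same lemma gives
\[
\PP(\mathsf G\mid\cV)=1-e^{-(1+o(1))Y}.
\]
Since $\PP(\mathsf A^c)\to0$, we have $\EE[Y;\mathsf A^c]=o(\xi)$. Thus $\PP(\mathsf G)=1-e^{-\xi}+o(\xi)$, which proves \eqref{goal}. \qed

\section{Contacts and ghost fields}\label{s4}

For $f:\Z\to[0,\infty]$ define
\[
m_f(\cC):=\sum_{z\in\cC\cap\Z}f(z)|\phi_z|,\qquad F_f:=1-e^{-m_f},\qquad u_f^D(x):=\EE^D[|\phi_x|F_f(\cC_x)].
\]
We write $\omega_{f,f'}$ for $\omega_{F_f,F_{f'}}$. A set $A$ in a subscript stands for $f=\infty\cdot\one_A$, which agrees with the notation of Lemma \ref{weight}. A number $h$ stands for the constant function $f\equiv h$; then $u_h$ is a constant. By (P3), $u_f^D\le u_f$.

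\begin{lemma}\label{ibp}
If $x\notin D$ and $f(x)<\infty$, then
\begin{equation}\label{id}
L_Du_f^D(x)=f(x)\,\EE^D[1-F_f(\cC_x)]-\widetilde\omega^D_f(x),
\end{equation}
where
\[
\widetilde\omega^D_f(x):=\frac1{2d}\sum_{y\sim x}\EE^D\big[|\phi_y|F_f(\cC_x)F_f(\cC_y);x\nlr y\big].
\]
\end{lemma}

\begin{proof}
Write $F_z:=F_f(\cC_z)$. Given the vertex values, the edges $\{y,z\}$ outside $D$ are free of zeros independently, with probabilities $1-e^{-(\phi_y\phi_z)_+/d}$. Let $\Psi:=\operatorname{sgn}(\phi_x)\,\EE^D[F_x\mid\phi|_{\Z}]$. As a function of $\phi_x$, it is Lipschitz and vanishes at $0$. Gaussian integration by parts gives
\[
\EE^D[L_D\phi(x)\,\Psi]=\EE^D[\partial\Psi/\partial\phi_x].
\]
By (P2), $\EE^D[\phi_y\Psi]=\EE^D[|\phi_y|F_y;x\lr y]$. So the left side equals
\[
L_Du_f^D(x)+\frac1{2d}\sum_{y\sim x}\EE^D[|\phi_y|F_y;x\nlr y].
\]
On the right side, differentiating $e^{-m_f}$ contributes $f(x)\EE^D[1-F_x]$. Opening the edge $\{x,y\}$ increases $F_x$ by $(1-F_x)F_y\one_{x\nlr y}$. Hence differentiating the probability of this edge contributes
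\[
\frac1d\,\EE^D\big[|\phi_y|(1-F_x)F_y;x\nlr y,\ \phi_x\phi_y>0\big]=\frac1{2d}\,\EE^D\big[|\phi_y|(1-F_x)F_y;x\nlr y\big].
\]
Comparing the two sides proves the lemma.
\end{proof}

In particular, $L_Du_f^D\le f$. For constant $h$, translation invariance gives
\begin{equation}\label{hom}
\omega_{h,h}=2\widetilde\omega_h=2h\,\EE[1-F_h(\cC_0)].
\end{equation}
If $f\le h$, then $0\le\widetilde\omega_f\le\widetilde\omega_h\le h$, and so $|\Delta u_f|\le h$.

The next lemma bounds $u^D_f$ from below, and shows that a long connection is unlikely to avoid a strong ghost field. We write $\bar q$ for the extension of $q$ to $\Zt$ that is linear on each edge.

\begin{lemma}\label{mix}
Let $f$ be bounded.
\begin{enumerate}
\item[(a)] For $x\notin D$, $u_f^D(x)\ge u_f(x)-E_x[\bar u_f(X_D);\tau_D<\infty]$.
\item[(b)] For finite $A\subset\Z$, the function $v(x):=\EE[|\phi_x|(1-F_f(\cC_x));x\lr A]$ is subharmonic off $A$. If $r\ge1$, $f\ge h>0$ on $B_x(r)$, and $A\cap B_x(3r)=\emptyset$, then
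\[
v(x)\lesssim\frac{\theta_d(r)\,u_f(x)}{hr^2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By monotone convergence we may assume that $f$ has finite support. To each $z$ with $f(z)>0$, attach a pendant interval. The doubled lengths of these intervals are independent exponential variables of rates $f(z)^2/2$. (Pendant cables were used to encode killing in \cite{DPRcap}.) The GFF extends along them by independent Brownian motions. Given the lengths, (P1)--(P3), Lemma \ref{walk}(a) and Lemma \ref{ibp} hold on the enlarged graph. The only change is that pendant intervals met by the zero set contribute to $k$.

Given $\phi_z$, the tip of the interval at $z$ is disconnected from $z$ with probability $e^{-f(z)|\phi_z|}$. Let $Z^D_f$ be the union of the clusters of the tips under $\PP^D$. By (P1), every cluster functional $\Phi$ satisfies
\begin{equation}\label{mixture}
\EE^D\big[\Phi(\cC_x)(1-F_f(\cC_x))\big]=\EE\Big[\EE^{D\cup Z_f^D}[\Phi(\cC_x)]\Big].
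\end{equation}
By (P3), we can couple these sets so that $Z_f^D\subset Z_f:=Z_f^\emptyset$.

(a) We have $F_f=\int_0^1m_f(1-F_{\lambda f})\,d\lambda$. So \eqref{mixture} and (P2) give
\[
u_f^D(x)=\int_0^1\EE\big[G_{D\cup Z^D_{\lambda f}}f(x)\big]d\lambda\ge\int_0^1\EE\big[G_{D\cup Z_{\lambda f}}f(x)\big]d\lambda .
\]
The potential $q:=G_{Z_{\lambda f}}f$, viewed on the metric graph, is convex on each edge of $\Z$. Hence it is at most $\bar q$, and the strong Markov property gives
\[
G_{D\cup Z_{\lambda f}}f(x)\ge q(x)-E_x[\bar q(X_D);\tau_D<\infty].
\]
The law of $X_D$ does not depend on the pendant intervals. Averaging, and using the first equality above with $D=\emptyset$, proves (a).

(b) By \eqref{mixture}, $v=\EE[u_A^{Z_f}]$. By Lemma \ref{ibp}, $L_{Z_f}u_A^{Z_f}\le0$ off $A$, so $v$ is subharmonic there by \eqref{LD}. On $B_x(r+1)$ we have $u_A^{Z_f}\le u_A\lesssim\theta_d(r)$. Lemma \ref{walk}(a) and \eqref{mixture} now give
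\[
v(x)\lesssim\frac{\theta_d(r)}{r^2}\,\EE\sum_{z\in B_x(r)}G_{Z_f}(x,z)\le\frac{\theta_d(r)}{hr^2}\,\EE\big[|\phi_x|\,m_f(\cC_x)e^{-m_f(\cC_x)}\big].
\]
It remains to use $me^{-m}\le1-e^{-m}$.
\end{proof}

\begin{lemma}\label{apriori}
\begin{enumerate}
\item[(a)] If $f\le h$ on $B_x(r)$, then $u_f(x)+\EE F_f(\cC_x)\lesssim\theta_d(r)+hr^2$. In particular, $u_{\lambda\theta/N^2}\lesssim\sqrt\lambda\,\theta$ for $1\le\lambda\le N$.
\item[(b)] If $h\asymp\theta/N^2$, then $u_h\asymp\theta$ and $u_h^D\ge u_hp_D^\infty$.
\item[(c)] If $\|f\|_\infty\lesssim\theta/N^2$, then $u_f$ is $C\theta/N$-Lipschitz. For $t=\epsilon N^2\in[1,N^2]$,
\[
u_f^D\ge p_D^t\,\big(u_f-C\sqrt\epsilon\,\theta\big)-C\theta\,(p_D^t-p_D^\infty).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $F_f(\cC_x)\le\one\{x\lr\partial B_x(r)\}+h\sum_{z\in B_x(r)}|\phi_z|\one_{x\lr z}$. Apply Lemma \ref{weight} and (P2). For the last claim take $r=\lambda^{-1/4}N$.

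(b) Take $A=\partial B(4N)$ and $r=N$ in Lemma \ref{mix}(b). This gives $\theta\lesssim u_A(0)\le u_h+v(0)\lesssim u_h$. The upper bound follows from (a), and the bound on $u_h^D$ from Lemma \ref{mix}(a).

(c) We have $u_f\lesssim\theta$ and $|\Delta u_f|\lesssim\theta/N^2$. On $B_x(N)$, the function $u_f$ is thus a Green potential with density $O(\theta/N^2)$ plus a harmonic function of size $O(\theta)$. The standard difference estimates \cite[Chapters 4 and 6]{LL} give the Lipschitz bound.

Let $q$ be the right side of Lemma \ref{mix}(a). Off $D$, it satisfies $L_Dq=-\Delta u_f$ and $q\ge u_f-C\theta H_D$. By optional stopping,
\[
u_f^D(x)\ge q(x)\ge E_x\big[u_f(S_\sigma)-C\theta H_D(S_\sigma);\sigma<\tau_D\big]-C\theta N^{-2}\,tp_D^t(x).
\]
Since $E_x[\|S_\sigma-x\|^2;\sigma<\tau_D]\le tp_D^t(x)$, the Cauchy--Schwarz inequality gives $E_x[\|S_\sigma-x\|;\sigma<\tau_D]\le\sqrt t\,p_D^t(x)$. Conclude with the Lipschitz bound and \eqref{pdiff}.
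\end{proof}

\section{Factorization of the contact density}\label{s5}

\subsection{Escape from a cluster}
For $t\in[1,\infty]$ define
\[
V_f^t(x):=\EE^D\sum_\cC F_f(\cC)\,k_\cC(x)\,p^t_{D\cup\cC}(x),
\]
where the dependence on $D$ is left implicit. For $h\asymp\theta/N^2$, \eqref{flux} and Lemma \ref{apriori}(b) give
\begin{equation}\label{Vlow}
u_hV_f^\infty\le\omega^D_{h,f}.
\end{equation}
Our aim is to show that $V^t_f$ is close to $V_f^\infty$ when $t\asymp N^2$. Put $\Gamma(z):=\EE H_{\cC_0}(z)$ and
\[
\mathcal E(t):=\frac1t\sum_{j\ge0}(4^j\wedge t)\Big(\theta\wedge\sup_{|z|\ge2^j-2}\Gamma(z)\Big).
\]
Suppose that $\EE F_f(\cC_y)\lesssim\theta$ for all $y\sim x$. We claim that for $\eta\in(0,1)$,
\begin{equation}\label{Vdiff}
V_f^t(x)-V_f^\infty(x)\le C\mathcal E(t)+\eta V_f^t(x)+C\theta\,P_x\big(H_D(S_\sigma)>\eta\big),
\end{equation}
and that the last two terms can be dropped if $D=\emptyset$. To see this, apply \eqref{pdiff} with the bound $H_{D\cup\cC}\le H_\cC+\eta+\one\{H_D>\eta\}$. For the first and third summands, remove the killing by Lemma \ref{walk}(b). Then use
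\[
\EE^D[F_f(\cC_y)H_{\cC_y}(z)]\lesssim\theta\wedge\Gamma(z-y),\qquad P_0(|S_\sigma|\le r)\lesssim r^2/t\quad(r\ge1),
\]
where the first bound follows from (P3).

\begin{lemma}\label{small}
We have
\begin{equation}\label{Gamma}
\Gamma(z)\lesssim(1+|z|)^{-2}\big(\log(2+|z|)\big)^{-2/5}.
\end{equation}
Moreover, $\sup_{t\le N^2}t\,\mathcal E(t)\to0$. For $d\ge7$, this supremum is $O(N^{-2/3})$.
\end{lemma}

For $d=6$, a sharper bound of this kind, on the capacity of the cluster inside a box, is proved in \cite{Gao}. Here we derive what we need from \eqref{onearm}.

\begin{proof}
Since $H_{\cC_0}(z)\lesssim\sum_{y\in\cC_0\cap\Z}G(z,y)$, (P2) gives $\Gamma(z)\lesssim(1+|z|)^{4-d}$. For $d\ge7$, this implies \eqref{Gamma} and
\[
t\,\mathcal E(t)\lesssim\sum_j4^j(N^{-2}\wedge8^{-j})\lesssim N^{-2/3}.
\]

Let $d=6$. Split the sum defining $\mathcal E(t)$ at $2^j=N/\log N$ and at $2^j=N$. The bound $\Gamma(z)\lesssim(1+|z|)^{-2}$ then gives $t\,\mathcal E(t)\lesssim\log\log N$ for $t\le N^2$. Take $D=\emptyset$ and $h=\theta/N^2$. By \eqref{hom}, \eqref{Vlow} and \eqref{Vdiff},
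\[
V_h^{N^2}\lesssim N^{-2}\log\log N .
\]
Now let $|x|$ be large, and choose $N=\lfloor|x|/4\rfloor$. We use Lemma \ref{apriori}(b), and then \eqref{flux} twice, exchanging the roles of the two clusters:
\begin{align*}
u_h\,\EE\big[|\phi_0|e_{\cC_0}(x)\big]&\le\EE\big[|\phi_0|k_{\cC_0}(x)u_h^{\cC_0}(x)\big]
=\sum_{y\sim x}\EE\big[w_{xy}F_h(\cC_x)|\phi_0|;0\lr y\big]\\
&=\sum_{y\sim x}\EE\Big[F_h(\cC_x)\frac{G_{\cC_x}(y,0)}{s_{\cC_x}(y,x)};\ y\notin\cC_x\Big].
\end{align*}
By Lemma \ref{walk}(a) with $r=N$, we have $G_{\cC_x}(y,0)\lesssim G(0,x)\,p^{N^2}_{\cC_x}(y)$. By translation invariance, the last sum is therefore $O(G(0,x)V_h^{N^2})$. Since $u_h\asymp N^{-2}(\log N)^{1/2}$, we obtain
\[
\EE\big[|\phi_0|e_{\cC_0}(x)\big]\lesssim G(0,x)\big(\log(2+|x|)\big)^{-2/5}.
\]
This also holds for bounded $|x|$, because $e_{\cC_0}\le2$. By (P3), $\Gamma(z)\lesssim\EE[|\phi_0|H_{\cC_0}(z)]$. Insert \eqref{eqm} and sum over $x$, treating $|x|\le|z|^{1/2}$ separately. This gives \eqref{Gamma}. Splitting $\mathcal E(t)$ as before, we now find $t\,\mathcal E(t)\lesssim(\log N)^{-2/5}\log\log N$.
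\end{proof}

\subsection{Factorization}
For the rest of the paper, except in the last part of Section \ref{s6}, we set
\begin{equation}\label{defa}
h:=\theta/N^2,\qquad a:=u_h^2/(hN^2)\asymp\theta .
\end{equation}
A sequence $f=f_N$ is \emph{tame} on an open set $O\subset\R$ if $f\lesssim\theta/N^2$ on $O_N$. By Lemma \ref{apriori}(a), $u_f(x)$ and $\EE F_f(\cC_x)$ are then $O(\theta)$ when $x/N$ lies in a compact subset of $O$. A sequence of zero sets $D=D_N$ is \emph{negligible} if
\[
\capa(D)\lesssim N^{d-2}(\log N)^{-3/8}.
\]
Test functions $\psi\in C_c^\infty(O)$ are nonnegative, and $\av{q}:=N^{-d}\sum_x\psi(x/N)q(x)$.

\begin{lemma}\label{esc}
Let $f,f'$ be tame on $O$, let $D$ be negligible, and let $t=\epsilon N^2$ with $\epsilon\in(0,1]$ fixed. Then
\begin{gather}
\av{\omega^D_{f,f'}}\lesssim\theta N^{-2},\qquad \av{V_f^\infty}\lesssim N^{-2},\qquad \av{V_f^t-V_f^\infty}=o(N^{-2}),\label{esc1}\\
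\av{\omega^D_{f,f'}-\omega^D_{f',f}}=o(\theta N^{-2}),\qquad\av{\omega^D_{f,f}-2\widetilde\omega^D_f}=o(\theta N^{-2}).\label{esc2}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{id} and \eqref{LD}, $\widetilde\omega_f^D\le f+\Delta u_f^D$ on $O_N$. Summation by parts gives $\av{\widetilde\omega_f^D}\lesssim\theta N^{-2}$. Apply this to $f+f'$, and note that $\omega^D_{f,f'}(x)\le\sum_{|y-x|\le1}\widetilde\omega^D_{f+f'}(y)$. This proves the first bound in \eqref{esc1}. The second follows from \eqref{Vlow}. Exchanging the endpoints of each edge changes $\psi(x/N)$ by $O(1/N)$, which gives \eqref{esc2}.

For the third bound, average \eqref{Vdiff}. We have $\mathcal E(t)=o(N^{-2})$ by Lemma \ref{small}. By Lemma \ref{walk}(c), for fixed $\eta$,
\[
\theta N^{-d}\sum_xP_x(H_D(S_\sigma)>\eta)=\theta N^{-d}\#\{H_D>\eta\}\le C(\eta)\,\theta(\log N)^{-\frac{3d}{8(d-2)}}.
\]
This is $o(N^{-2})$ by \eqref{onearm}, because for $d=6$ the exponent is $\frac9{16}>\frac12$. Let $N\to\infty$ and then $\eta\to0$.
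\end{proof}

\begin{proposition}\label{fact}
Let $D$ be negligible, let $f,f'$ be tame on $O$, and let $U,U'$ be continuous on $O$.
\begin{enumerate}
\item[(a)] If $\limsup u_f(\lfloor N\cdot\rfloor)/a\le U$ and $\limsup u_{f'}(\lfloor N\cdot\rfloor)/a\le U'$ locally uniformly on $O$, then
\[
\limsup_{N\to\infty}\frac{N^2}a\av{\omega^D_{f,f'}}\le2\int\psi\,UU'.
\]
\item[(b)] If $O=\R$, and $u_f(\lfloor N\cdot\rfloor)/a\to U$ and $u_{f'}(\lfloor N\cdot\rfloor)/a\to U'$ locally uniformly, then $\frac{N^2}a\av{\omega^D_{f,f'}}\to2\int\psi\,UU'$.
\end{enumerate}
Both statements also hold along subsequences.
\end{proposition}

\begin{proof}
By \eqref{esc1}, we may pass to a subsequence along which $u_h/a\to c_0\in(0,\infty)$ and the measures $N^{2-d}\sum_xV^\infty_{f'}(x)\delta_{x/N}$ converge vaguely on $O$ to some $\nu_{f'}$. We define $\nu_h$ in the same way.

\textbf{Step 1: integrating out one cluster.} Apply Lemma \ref{walk}(a) to $u_f^{D\cup\cC}\le u_f$, with $t=\epsilon N^2$ and $r=\epsilon^{1/4}N$. For $x/N\in\operatorname{supp}\psi$ and large $N$, it gives
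\[
u_f^{D\cup\cC}(x)\le a\,p^t_{D\cup\cC}(x)\big[U(x/N)+o_\epsilon(1)\big],
\]
where $o_\epsilon(1)\to0$ as $\epsilon\to0$, uniformly in $\cC$ and $x$. Insert this in \eqref{flux}, use \eqref{esc1}, and let $\epsilon\to0$. We obtain
\begin{equation}\label{step1}
\limsup_{N\to\infty}\frac{N^2}a\av{\omega^D_{f,f'}}\le\int\psi\,U\,d\nu_{f'}.
\end{equation}
Suppose that $f$ is tame on $\R$ and $u_f(\lfloor N\cdot\rfloor)/a\to U$. Then Lemma \ref{apriori}(c) supplies the matching lower bound, and \eqref{step1} holds with a limit and with equality. In particular this applies to $f=h$, with $U=c_0$.

\textbf{Step 2: the constant ghost field.} By Lemmas \ref{apriori}(b) and \ref{walk}(a),
\[
u_h(1-H_D)\le u_h^D\le u_h,\qquad u_h^D\lesssim\theta\,p_D^{N^2}.
\]
By \eqref{eqm}, the average of $H_D$ over any box of size $O(N)$ is $o(1)$. In particular, $D$ contains a vanishing fraction of its vertices. Summation by parts gives $\av{\Delta u_h^D}=\av{\Delta(u^D_h-u_h)}=o(\theta N^{-2})$. Also, Lemma \ref{walk}(c) gives $\sum_xk_D(x)u_h^D(x)=o(\theta N^{d-2})$. Hence $\av{L_Du_h^D}=o(\theta N^{-2})$ by \eqref{LD}.

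Now \eqref{id}, \eqref{esc2} and the identity $hN^2/a=(u_h/a)^2$ yield
\[
\frac{N^2}a\av{\omega^D_{h,h}}\to2c_0^2\int\psi .
\]
By Step 1, this means that $\nu_h=2c_0\,dx$.

\textbf{Step 3: symmetry.} By \eqref{esc2}, and by Step 1 applied to the pairs $(h,f')$ and $(f',h)$,
\[
c_0\int\psi\,d\nu_{f'}=\lim\frac{N^2}a\av{\omega^D_{h,f'}}=\lim\frac{N^2}a\av{\omega^D_{f',h}}\le2c_0\int\psi\,U'.
\]
In case (b), the last inequality is an equality. Thus $\nu_{f'}\le2U'dx$, with equality in case (b). Substituting this in Step 1 finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{hit}}\label{s6}

\begin{proposition}\label{conv}
\begin{enumerate}
\item[(a)] Let $\varphi\ge0$ be continuous with compact support, and let $f=aN^{-2}\varphi(\cdot/N)$. Then $u_f(\lfloor N\cdot\rfloor)/a\to U_\varphi$ locally uniformly.
\item[(b)] Let $K$ be compact. Then $\liminf u_{K_N}(\lfloor N\cdot\rfloor)/a\ge U_{K^\circ}$ on $K^c$, and $\limsup u_{K_N}(\lfloor N\cdot\rfloor)/a\le U_K$ locally uniformly on $K^c$.
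\end{enumerate}
\end{proposition}

\begin{proof}
(a) By Lemma \ref{apriori}, every subsequence has a further subsequence with a locally uniform limit $U\ge0$. Since $u_f\le Gf$, this limit vanishes at infinity. By \eqref{id},
\[
\Delta u_f(x)=\widetilde\omega_f(x)-f(x)\big(1-\EE F_f(\cC_x)\big).
\]
Test this against $\psi$, and use \eqref{esc2} and Proposition \ref{fact}(b). We find that $U$ solves \eqref{pde}, so $U=U_\varphi$.

(b) If $\varphi$ is supported in $K$, then $u_{K_N}\ge u_f$. Letting $\varphi\uparrow\infty\cdot\one_{K^\circ}$ proves the lower bound.

For the upper bound, let $K^r$ be the closed $r$-neighborhood of $K$ in the sup norm. Fix a small $r>0$ and a large $\lambda$, and choose $\varphi$ with $\lambda\one_{K^{6r}}\le\varphi\le\lambda\one_{K^{7r}}$. Let $v$ be the function in Lemma \ref{mix}(b) for $A=K_N$, so that $u_{K_N}\le u_f+v$. Suppose that the distance from $x$ to $NK$ lies in $[4rN,5rN]$. That lemma, with radius $rN$, and Lemma \ref{apriori}(a) give
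\[
v(x)\lesssim\frac{\theta_d(rN)\,\sqrt\lambda\,\theta}{\lambda ar^2}\lesssim r^{-4}\lambda^{-1/2}a .
\]
The function $v$ is subharmonic off $K_N$ and vanishes at infinity. So the same bound holds at all points at distance at least $4rN$ from $NK$. Now use (a) and $U_\varphi\le U_{K^{7r}}$, and let $\lambda\to\infty$. Finally let $r\to0$. Since $\cR$ is compact, $U_{K^{7r}}\downarrow U_K$, and the convergence is locally uniform on $K^c$ by Dini's theorem.
\end{proof}

Apply (b) at $x=0$ to $K=\{1\le|z|\le2\}$. By scaling and the connectedness of $\cR$, we have $U_{K^\circ}(0)=U_K(0)=U_*$. Since $\PP(0\lr K_N)=2\theta$, Lemma \ref{weight} gives
\begin{equation}\label{a}
a=(1+o(1))\sqrt{2\pi G(0,0)}\;\theta/U_* .
\end{equation}
The first assertion of Theorem \ref{hit} follows from \eqref{a}, Lemma \ref{weight} and Proposition \ref{conv}(b).

\textbf{When $d\ge7$.} For $h>0$ put $\kappa(h):=h/u_h^2$. By \eqref{defa} and \eqref{a}, it suffices to show that $\kappa(h)$ converges as $h\to0$. The limit is then positive and finite, since $\kappa(h)\asymp1$ by Lemma \ref{apriori}(b).

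Take $D=\emptyset$, $h_1,h_2\asymp N^{-4}$ and $t=N^{5/3}$. By \eqref{Vlow}, \eqref{flux} and Lemma \ref{walk}(a) with $r\to\infty$,
\[
u_{h_1}V^\infty_{h_2}\le\omega_{h_1,h_2}\le(u_{h_1}+h_1t)V^t_{h_2}.
\]
We have $V^\infty_{h_2}\lesssim N^{-2}$. By \eqref{Vdiff} and Lemma \ref{small}, we also have $V^t_{h_2}-V^\infty_{h_2}\lesssim N^{-7/3}$. Hence
\[
\omega_{h_1,h_2}=u_{h_1}V^\infty_{h_2}+O(N^{-13/3}).
\]
The case $h_1=h_2$ and \eqref{hom} give $V_{h_2}^\infty=2\kappa(h_2)u_{h_2}+O(N^{-7/3})$. Therefore
\[
\omega_{h_1,h_2}=2\kappa(h_2)u_{h_1}u_{h_2}+O(N^{-13/3}).
\]
By translation invariance, the left side is symmetric in $h_1,h_2$. So $|\kappa(h_1)-\kappa(h_2)|\lesssim h_1^{1/12}$ whenever $h_1/2\le h_2\le h_1$. Summing over dyadic scales shows that $\kappa$ converges. \qed

\section{Proof of Proposition \ref{lln}}\label{s7}

Put $m:=aN^{d-2}J(\delta)$. By \eqref{a}, we must show that $W/m\to1$ in $L^1$.

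\subsection{First moment}

\begin{lemma}\label{first}
If $D$ is negligible, then $\EE^DW/m\to1$.
\end{lemma}

\begin{proof}
Fix a small $\epsilon>0$. Let $\psi$ be supported in an open cube $Q\subset(-2,2)^d$ of side $\epsilon$. Choose finitely many closed cubes, with sides in $[\epsilon,2\epsilon]$ and disjoint from $\overline Q$, that cover all points of $[-3,3]^d$ at distance at least $3\epsilon$ from $Q$.

We may choose them so that each cube $K$ satisfies $\NN_x(\cR\cap K\ne\emptyset,\ \cR\cap K^\circ=\emptyset)=0$ for almost every $x\notin K$. Indeed, for a given center, this fails for only countably many side lengths. Then $U_K=U_{K^\circ}$ almost everywhere on $Q$ for every union $K$ of chosen cubes.

Let $K,K'$ be two such unions. We claim that
\begin{equation}\label{KK}
\frac{N^2}a\av{\omega^D_{K_N,K'_N}}\to2\int\psi\,U_KU_{K'} .
\end{equation}
The upper bound follows from Propositions \ref{fact}(a) and \ref{conv}(b). For the lower bound, replace $K_N$ and $K'_N$ by ghost fields with profiles $\varphi,\varphi'$ supported in $K$ and $K'$. This can only decrease the contact density. Apply Propositions \ref{fact}(b) and \ref{conv}(a), and let the profiles increase to infinity on $K^\circ$ and $K'^\circ$.

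Let $R$ be a set that meets $Q$ and is either connected or the rescaled vertex set of a cluster. Let $R^\sharp$ be the union of $Q$ and the chosen cubes that $R$ meets. If $R\subset[-3,3]^d$, then $R$ and $R^\sharp$ are at Hausdorff distance $O(\epsilon)$. Otherwise, neither is contained in $[-2,2]^d$. Hence, for a suitable constant $C$, the functions $F^\pm(R):=\one\{R^\sharp\in\cM_\delta^{\pm C\epsilon}\}$ satisfy
\[
\one\{R\in\cM_\delta^{-2C\epsilon}\}\le F^-(R)\le\one\{R\in\cM_\delta\}\le F^+(R)\le\one\{R\in\cM_\delta^{2C\epsilon}\}.
\]
Each $F^\pm$ depends only on which chosen cubes $R$ meets, and vanishes if it meets none. By inclusion--exclusion, it is a linear combination of indicators $\one\{R\cap K\ne\emptyset\}$, with $K$ a union of chosen cubes. Regard $F^\pm$ as functionals of the rescaled vertex set. By \eqref{KK} and bilinearity,
\[
\frac{N^2}a\av{\omega^D_{F^\pm,F^\pm}}\to2\int\psi(x)\,\NN_x[F^\pm(\cR)]^2\,dx .
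\]
Sum over a partition of unity of $[-1,1]^d$, and recall the factor $\frac12$ in the definition of $W$. Letting $\epsilon\to0$ and using \eqref{cont} completes the proof.
\end{proof}

\subsection{Second moment}
If $\cC_x\in\fM$, then $x\lr\partial B_x(cN)$ for some $c=c(\delta)>0$. So Lemmas \ref{ibp} and \ref{walk}(a) give, for every zero set $D$,
\begin{equation}\label{arm}
\EE^D[|\phi_x|;\cC_x\in\fM]\lesssim\theta\,p_D^{N^2}(x).
\end{equation}

Call $\cC\in\fM$ \emph{good} if $\capa(\cC\cap\Z)\le N^{d-2}(\log N)^{-3/8}$, and \emph{bad} otherwise. A cluster lies in the union of the edges incident to its vertices, so $\capa(\cC)\lesssim\capa(\cC\cap\Z)$. Hence the union of two good clusters is negligible. Let $W'$ be the part of $W$ that comes from pairs of good clusters.

Fix $z$ with $|z|=3N$. By \eqref{eqm}, a bad cluster has $H_\cC(z)\gtrsim(\log N)^{-3/8}$. Thus \eqref{Gamma} gives
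\[
\PP(\cC_y\text{ is bad})\lesssim N^{-2}(\log N)^{3/8-2/5}=o(N^{-2}),\qquad y\in B(N).
\]
By \eqref{flux}, \eqref{arm} and Lemma \ref{walk}(b),
\begin{equation}\label{bad}
\EE[W-W']\lesssim\theta\sum_{y\in B(N)}\PP(\cC_y\text{ is bad})=o(m).
\end{equation}

We next bound $\EE[W'W]$. Expand $W'$ as a sum over edges $\{x,y\}$. For each term put $D=\cC_x\cup\cC_y$, and split $W$ into three parts according to how many of the two clusters at a contact are in $D$.

\textbf{Neither cluster is in $D$.} By (P1), this part has conditional expectation $\EE^DW$. Lemma \ref{first} holds for every negligible sequence, so $\EE^DW\le(1+o(1))m$ uniformly over the sets $D$ that occur. The contribution is at most $(1+o(1))m^2$.

\textbf{Exactly one cluster is in $D$.} The summand of $W'$ is $\cV$-measurable. By \eqref{swap}, we may therefore replace each weight $w_{x'y'}$ with $x'\notin D$ and $y'\in D$ by $|\phi_{x'}|/s_D(x',y')$. By (P1), \eqref{arm} and Lemma \ref{walk}(c), the resulting conditional expectation is at most
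\[
C\theta\sum_{x'}k_D(x')p_D^{N^2}(x')=o(m).
\]
The contribution is $o(m^2)$.

\textbf{Both clusters are in $D$.} The contribution is at most
\[
\sum_{x\sim y}\ \sum_{x'\sim y'}\EE\big[w_{xy}w_{x'y'};\ x\lr x',\ y\lr y',\ \cC_x,\cC_y\in\fM\big],
\]
where both sums are over ordered pairs. By the Gaussian tail of $\phi$, the terms with $x=x'$ add up to $O(m\log N)$. If $x\ne x'$, the two edges are distinct, so Lemma \ref{edge} lets us apply \eqref{swap} to both. Drop the condition $\cC_x\in\fM$, and condition on $\cC_y$. By (P1) and (P2), these terms add up to at most
\[
\EE\sum_{\cC\in\fM}\sum_xk_\cC(x)\sum_{x'\ne x}G_\cC(x,x')k_\cC(x').
\]
The innermost sum is the probability that the walk from $x$ is killed from a vertex other than $x$. For this, the walk must leave $x$ before being killed there, which has probability at most $1/k_\cC(x)$. So the expression is at most
\[
2d\sum_y\PP(\cC_y\in\fM)\lesssim N^d\theta .
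\]
Since $m^2\asymp N^{2d-4}\theta^2$, this is $o(m^2)$ by \eqref{many}.

Altogether, $\EE[W'^2]\le\EE[W'W]\le(1+o(1))m^2$. By Lemma \ref{first} and \eqref{bad}, $\EE W'=(1+o(1))m$. Hence $W'/m\to1$ in $L^2$, and \eqref{bad} gives $W/m\to1$ in $L^1$. This proves Proposition \ref{lln}, and with it Theorem \ref{main}. \qed

\end{document}
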